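\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\numberwithin{equation}{section}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\conv}{\operatorname{conv}}

\begin{document}

\title[The Bieri--Strebel theorem in higher dimensions]{The Bieri--Strebel theorem in higher dimensions for soluble linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20J05; Secondary 20F16, 20F65}
\keywords{Sigma invariants, finiteness properties, soluble linear groups, nilpotent-by-abelian groups}

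\begin{abstract}
Let $G$ be a linear group of type $FP_m$ with no non-abelian free subgroup. We prove that any $m$ points of the complement of $\Sigma^1(G)$ lie in an open hemisphere, and that their convex hull misses $\Sigma^m(G;\BZ)$. This extends the Bieri--Strebel theorem from $m=2$ to all $m$. For nilpotent-by-polycyclic groups and (locally finite)-by-polycyclic groups we prove the same about the invariant $\Sigma^1$ of the largest metabelian quotient. It follows that a nilpotent-by-abelian group with first Betti number $n$ has type $F_\infty$ as soon as it has type $FP_{n+1}$ over $\BQ$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem}
Let $G$ be a finitely presented group with no non-abelian free subgroup. Two theorems constrain the complement $\Sigma^1(G)^c$ of its Bieri--Neumann--Strebel invariant. First, no two of its points are antipodal; this is due to Bieri and Strebel \cite{BS80} for the metabelian quotients of $G$, and to Bieri, Neumann and Strebel \cite{BNS} in general. Second, the arc joining two of its points misses $\Sigma^2(G)$; this is due to Kochloukova \cite{Ko02}.

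The problem considered here is whether the corresponding statements about $m$ points hold when $G$ has type $FP_m$. The proofs for $m=2$ produce a free subgroup from an action on a tree, and no substitute for this step is known when $m>2$. We solve the problem for linear groups, in all dimensions and over all fields. For arbitrary groups without free subgroups we do not settle it.

\subsection{The Sigma invariants of a group}
Let $G$ be finitely generated, with commutator subgroup $G'$ and second commutator subgroup $G''$. The sphere $S(G)$ consists of the non-zero characters $\chi:G\to\BR$, taken up to positive multiples. We identify $S(G)$ with $S(G/G'')$, and write $A^c$ for the complement of a subset $A$.

Groups act on the left, so the edges of a Cayley graph join $g$ to $gs$. The point $[\chi]$ belongs to $\Sigma^1(G)$ if the subgraph spanned by the monoid $G_\chi=\{g\mid\chi(g)\geq0\}$ is connected. The choice of finite generating set does not matter. If $R$ is a non-zero commutative ring and $G$ has type $FP_m(R)$, then $[\chi]$ belongs to $\Sigma^m(G;R)$ if the trivial module $R$ has type $FP_m$ over $RG_\chi$. Whenever the sets are defined,
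$$\Sigma^m(G)\subseteq\Sigma^m(G;\BZ)\subseteq\Sigma^m(G;\BQ),$$
where $\Sigma^m(G)$ is the homotopical invariant. Likewise, type $F_m$ implies type $FP_m=FP_m(\BZ)$, which implies type $FP_m(\BQ)$. We work over $\BQ$ because this gives the strongest statements.

A set $\Delta\subseteq S(G)$ is {\it $m$-tame} if $\chi_1+\dots+\chi_k\neq0$ whenever $1\leq k\leq m$ and all $[\chi_i]\in\Delta$. Equivalently, any $m$ points of $\Delta$ lie in an open hemisphere. The set of points $[\chi_1+\dots+\chi_k]$ given by such sums is denoted by $\conv_{\leq m}\Delta$.

\subsection{Earlier work}
We will use three known theorems.

\begin{theorem}[Bieri--Renz \cite{BR}]\label{BR}
Let $G$ have type $FP_m(R)$.
\begin{enumerate}
\item $\Sigma^m(G;R)$ is open in $S(G)$.
\item Let $[\chi]\in\Sigma^m(G;R)$. There are a free $RG$-resolution $X\to R$, with $X_0=RG$ and with finite bases in degrees $\leq m$, and a chain endomorphism $\varphi$ of $X$ lifting the identity of $R$, with the following property. For each basis element $x$ of degree $\leq m$, the chain $\varphi(x)$ is a linear combination of elements $gy$ with $y$ a basis element and $\chi(g)\geq1$.
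\end{enumerate}
\end{theorem}

In (2) one takes a power of the endomorphism given by \cite[Thm.~4.1]{BR}. That paper is written over $\BZ$, and its proofs apply to any $R$.

\begin{theorem}[Bieri--Groves \cite{BG84}]\label{BG}
If $H$ is a finitely generated metabelian group, the cone over $\Sigma^1(H)^c$ is a finite union of convex polyhedral cones defined over $\BQ$.
\end{theorem}

A soluble-by-finite group is {\it constructible} if it can be built from the trivial group by finitely many finite extensions and ascending HNN extensions. Such a group has type $F_\infty$ and finite Pr\"ufer rank \cite{BB}.

\begin{theorem}[Bieri--Strebel \cite{BS82}; see also \cite{BNS}]\label{BS}
Let $G$ be finitely generated with $G'$ nilpotent. Then $\Sigma^1(G)=\Sigma^1(G/G'')$, and $G$ is constructible if and only if $\Sigma^1(G)^c$ lies in an open hemisphere.
\end{theorem}

For $m>2$ the problem has been studied mainly for metabelian groups, where its two parts are one half of the $FP_m$-Conjecture and one half of the $\Sigma^m$-Conjecture. Bieri and Groves \cite{BG82} showed that type $FP_m$ forces $G'\otimes K$ to be an $m$-tame module for every field $K$. Tameness of $\Sigma^1(G)^c$ itself was proved by \AA berg \cite{Ab} in finite Pr\"ufer rank, and by Noskov \cite{No} and Kochloukova \cite{Ko96} for split extensions and for torsion modules; see \cite{KM} for a summary. The $\Sigma^m$-Conjecture was proved by Meinert \cite{Me} in finite Pr\"ufer rank, and by Harlander and Kochloukova \cite{HK} for $m=2$.

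These results do not carry over to a group with nilpotent commutator subgroup. One cannot pass to $G/G''$, because finiteness properties are not inherited by quotients in this class of groups \cite{Abels}. Nor can one follow \cite{BG82} and read off exterior powers of $G'/G''$ from the homology of $G'$, because commutators kill such classes.

\subsection{The results}
A group is {\it locally finite-by-nilpotent} if each of its finitely generated subgroups has a finite normal subgroup with nilpotent quotient. Locally nilpotent groups and locally finite groups are examples.

\medskip
{\bf Theorem A.} {\it Let $G$ have type $FP_m(\BQ)$, $m\geq1$. Suppose $G$ has a locally finite-by-nilpotent normal subgroup $N$ such that $G/NG''$ is polycyclic. Then $\Sigma^1(G/G'')^c$ is $m$-tame, and
$$\conv_{\leq m}\Sigma^1(G/G'')^c\subseteq\Sigma^m(G;\BQ)^c.$$}

The hypothesis holds in particular when $G/N$ is polycyclic-by-finite. Nothing is assumed about rank, torsion, nilpotency class or splitting.

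\medskip
{\bf Theorem B.} {\it Let $G$ be a linear group with no non-abelian free subgroup or, more generally, a virtually nilpotent-by-abelian group. If $G$ has type $FP_m(\BQ)$, $m\geq1$, then $\Sigma^1(G)^c$ is $m$-tame and $\conv_{\leq m}\Sigma^1(G)^c\subseteq\Sigma^m(G;\BQ)^c$.}

\medskip
Kropholler \cite{Kr} proved that soluble groups of type $FP_\infty$ are constructible. For nilpotent-by-abelian groups we find a dimension in which this already happens, and it depends only on the first Betti number.

\medskip
{\bf Theorem C.} {\it Let $G'$ be nilpotent and let $G/G'$ have torsion-free rank $n$. If $G$ has type $FP_{n+1}(\BQ)$, then $G$ is constructible, and so has type $F_\infty$. For no $n\geq1$ can $n+1$ be lowered to $n$.}

\medskip
The use of ascending unions in the proof comes from the computation of the Sigma invariants of Thompson's group $F$ by Bieri, Geoghegan and Kochloukova \cite{BGK}. To treat the arc between the two points of $\Sigma^1(F)^c$, they pass to discrete characters and write a kernel as an ascending union. A finiteness hypothesis then confines certain supports to an interval bounded away from both ends, which is impossible, and openness deals with the remaining characters. We use $k$ ascending unions at once. The analogue of the interval is a simplex, and what gets confined is the support of a cochain. The faces of the simplex are made impassable by a rank-one local system. Rank-one local systems were related to Sigma invariants, in a different way, in \cite{PS}, and characters of a module that vanish on a half-space are familiar from algebraic dynamics \cite{ELMW}.

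Section \ref{Proof} contains the proof of Theorem A. Theorems B and C are deduced from it in Section \ref{Linear}.

\section{Proof of Theorem A}\label{Proof}

Put $Q=G/G'$ and $\Delta=\Sigma^1(G/G'')^c$. We have $(N\cap G')G''=NG''\cap G'$, and both $G/NG''$ and $Q$ are polycyclic. So we may replace $N$ by $N\cap G'$, and we assume from now on that $N\leq G'$.

\subsection{Reduction to discrete characters}

\begin{prop}\label{main}
Let $\chi_1,\dots,\chi_k:G\to\BZ$ be non-zero characters with $[\chi_i]\in\Delta$ and $1\leq k\leq m$. Put $\chi=\chi_1+\dots+\chi_k$. Neither of the following can occur:
\begin{enumerate}
\item[(I)] $\chi=0$, and any $k-1$ of the $\chi_i$ are linearly independent;
\item[(II)] the $\chi_i$ are linearly independent, and $[\chi]\in\Sigma^m(G;\BQ)$.
\end{enumerate}
\end{prop}

Theorem A follows from this. Suppose $\Delta$ is not $m$-tame, and take a relation $\chi_1+\dots+\chi_k=0$ with $k$ minimal. By Theorem \ref{BG}, the tuple $(\chi_1,\dots,\chi_k)$ lies in a product of rational polyhedral cones contained in the cone over $\Delta$. The tuples in this product with sum zero form a rational polyhedral cone. So we may take the $\chi_i$ to be rational, and then integral. If $k-1$ of them were linearly dependent, adding a suitable multiple of the dependence would give a shorter relation with positive coefficients. Thus we are in case (I).

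Suppose instead that $\conv_{\leq m}\Delta$ meets $\Sigma^m(G;\BQ)$. By Theorems \ref{BR}(1) and \ref{BG}, it does so at a point $[\chi_1+\dots+\chi_k]$ with all $\chi_i$ rational. This sum is a positive rational combination of a linearly independent subfamily. After rescaling we are in case (II).

For the rest of the section we suppose that (I) or (II) holds, and we derive a contradiction.

\subsection{One character}

The ascending union attached to a point of $\Delta$ provides a local system which is trivial over a half-space, and non-trivial all along its boundary.

\begin{lemma}\label{one}
Let $\eta:G\to\BZ$ be non-zero with $[\eta]\in\Delta$. There are a homomorphism $\psi:G'\to\BC^*$, a function $\theta:G\to\BC^*$, an element $b\in N$ and a subgroup $\Lambda$ of finite index in $(\ker\eta)/G'$ such that:
\begin{enumerate}
\item $\theta(ag)=\psi(a)\theta(g)$ for all $a\in G'$ and $g\in G$;
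\item for each $h\in G$ there is a number $\kappa(h)$ such that $\theta(gh)=\theta(g)$ whenever $\eta(g)\geq\kappa(h)$;
\item $\psi(gbg^{-1})\neq1$ whenever $gG'\in\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $t\in G$ such that $\eta(t)>0$ generates the image of $\eta$, and a finite set $S\subseteq\ker\eta$ such that $S\cup\{t\}$ generates $G$. Let $M$ be the subgroup generated by $G''$ and the sets $t^nSt^{-n}$, $n\geq0$. Then $\ker\eta$ is the ascending union of the subgroups $t^{-n}Mt^n$, and $\ker\eta=G'M$.

In the Cayley graph of $G/G''$, the image of an element $yt^n$ with $y\in M$ and $n\geq0$ is joined to $1$ by a path on which $\eta\geq0$. Since $[\eta]\in\Delta$, it follows that $M\neq\ker\eta$. Hence the union is strictly ascending. If $N$ were contained in $M$, this would give a strictly ascending chain of subgroups in the polycyclic group $G/NG''$. So we can choose $b\in N\setminus M$.

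The subgroup $G'\cap M$ contains $G''$, so it is normalized by $G'M$. Thus $B=G'/(G'\cap M)$ is a module for the finitely generated abelian group $(\ker\eta)/G'$. The cyclic submodule generated by $b$ is non-zero. It therefore maps onto a field, with $b\mapsto1$, and this field is finite because it is a finitely generated ring. Let $\Lambda$ be the subgroup that acts trivially on the field. Take a homomorphism from the additive group of the field to $\BC^*$ which is non-trivial on $1$, and pull it back to the cyclic submodule. Since $\BC^*$ is divisible, it extends to $B$. This defines $\psi$, and (3) holds.

Each $g\in G$ can be written as $ayt^n$ with $a\in G'$, $y\in M$ and $n\in\BZ$. Put $\theta(g)=\psi(a)$. This is well defined because $\psi$ is trivial on $G'\cap M$, and (1) holds. We always have $\theta(gt^{\pm1})=\theta(g)$. For $s\in S$ we have $gs^{\pm1}=ay(t^ns^{\pm1}t^{-n})t^n$, so $\theta(gs^{\pm1})=\theta(g)$ when $\eta(g)\geq0$. Writing $h$ as a word in $S\cup\{t\}$ gives (2).
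\end{proof}

Since $ga=(gag^{-1})g$, properties (1) and (2) imply
\begin{equation}\label{deep}
\psi(gag^{-1})=1\qquad\text{if }a\in G'\text{ and }\eta(g)\geq\kappa(a).
\end{equation}

\subsection{Several characters}

Apply Lemma \ref{one} to each $\chi_i$. We obtain $\psi_i,\theta_i,b_i,\Lambda_i$, and we let $\kappa(h)$ be a bound which works for all $i$. Let $L$ range over the positive integers which lie in the image of every $\chi_i$, and choose $u_i\in G$ with $\chi_i(u_i)=L$. Define
$$\psi(a)=\prod_i\psi_i(u_iau_i^{-1}),\qquad\theta(g)=\prod_i\theta_i(u_ig),\qquad d(g)=L+\min_i\chi_i(g).$$
All three depend on $L$, but $\kappa$ does not. The number $d(g)$ measures how deep $g$ lies in the region where every $\chi_i$ is at least $-L$. For $a\in G'$ and $g,h\in G$ we have
\begin{equation}\label{theta}
\begin{aligned}
\theta(ag)&=\psi(a)\theta(g),\\
\theta(gh)&=\theta(g)&&\text{if }d(g)\geq\kappa(h),\\
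\psi(gag^{-1})&=1&&\text{if }d(g)\geq\kappa(a).
\end{aligned}
\end{equation}
The next lemma says that $\psi$ is non-trivial along the whole boundary of the region, uniformly in $L$.

\begin{lemma}\label{wall}
For each $\rho>0$ there is a finitely generated subgroup $U\leq N$ with the following property. For all sufficiently large $L$, the homomorphism $\psi$ is non-trivial on $gUg^{-1}$ whenever $|d(g)|\leq\rho$.
\end{lemma}

\begin{proof}
Only finitely many cosets of $\Lambda_i$ in $Q$ satisfy $|\chi_i|\leq\rho$. So there is a finite set $T_i\subseteq G$ such that, whenever $|\chi_i(g)|\leq\rho$, we have $ghG'\in\Lambda_i$ for some $h\in T_i$. Let $C$ exceed all the numbers $\rho+|\chi_l(h)|+\kappa(b_i)$, where $1\leq i,l\leq k$ and $h\in T_i$.

Let $I$ be a set of indices for which the $\chi_l$, $l\in I$, are linearly independent, and let $i\in I$. Choose $w_{i,I}\in G$ with $w_{i,I}G'\in\Lambda_i$ and $\chi_l(w_{i,I})\geq C$ for all $l\in I\setminus\{i\}$. Let $U$ be generated by the finitely many elements $(hw_{i,I})b_i(hw_{i,I})^{-1}$ with $h\in T_i$.

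Suppose $L>\rho$ and $|d(g)|\leq\rho$. Then $\chi_l(u_lg)\geq-\rho$ for every $l$, and $|\chi_i(u_ig)|\leq\rho$ for some $i$. In case (II) let $I=\{1,\dots,k\}$. In case (I) some index $l_0$ has $\chi_{l_0}(g)\geq0$. Then $l_0\neq i$, and we let $I$ be the complement of $\{l_0\}$. Choose $h\in T_i$ with $u_ighG'\in\Lambda_i$, and put $g_1=ghw_{i,I}$.

Consider the factors of $\psi(g_1b_ig_1^{-1})$. The $i$th is not $1$, by Lemma \ref{one}(3). For $l\in I\setminus\{i\}$ we have $\chi_l(u_lg_1)\geq\kappa(b_i)$ by the choice of $C$. In case (I) this inequality also holds for $l=l_0$ once $L$ is large, because $\chi_{l_0}(u_{l_0}g)\geq L$ and $hw_{i,I}$ lies in a fixed finite set. By (\ref{deep}), all factors except the $i$th are $1$. Since $g_1b_ig_1^{-1}\in gUg^{-1}$, the lemma follows.
\end{proof}

We will combine this with a well-known vanishing property of nilpotent groups. Write $\BC_\omega$ for the one-dimensional module given by a homomorphism $\omega$ to $\BC^*$.

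\begin{lemma}\label{vanish}
If $\omega:W\to\BC^*$ is non-trivial on a locally finite-by-nilpotent normal subgroup of $W$, then $H^*(W;\BC_\omega)=0$.
\end{lemma}

\begin{proof}
The cohomology is dual to the homology with coefficients in $\BC_{\omega^{-1}}$, so it is enough to prove the statement for homology. By the Lyndon--Hochschild--Serre spectral sequence and a direct limit, we may assume that $W$ is finite-by-nilpotent. The homology of a finite normal subgroup with coefficients in $\BC_\omega$ is zero, or is $\BC_\omega$ in degree $0$, so we may assume that $W$ is nilpotent.

A central element $z$ acts on $H_*(W;\BC_\omega)$ both as the identity and as the scalar $\omega(z)$. So we are done unless $\omega$ is trivial on the centre $D$. In that case each $H_q(D;\BC_\omega)$ is a direct sum of copies of $\BC_\omega$ as a $W/D$-module, and induction on the nilpotency class applies.
\end{proof}

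\subsection{A complex with large stabilizers}\label{complex}

Fix a free $\BC G$-resolution $X\to\BC$ with $X_0=\BC G$ and with finite bases in degrees $\leq m$. In case (II) we obtain it from Theorem \ref{BR}(2) by extending scalars, so that it comes with the endomorphism $\varphi$. Let $j\leq m$, and let $U\leq N$ be finitely generated. We construct a complex which dominates the truncation $X_{\leq j}$, and which is assembled from resolutions of finitely generated subgroups of $N$ containing conjugates of $U$.

Define a subgroup $N_y$ for each basis element $y$ of degree $\leq j$, by descending induction on the degree. In degree $j$ put $N_y=U$. In lower degrees put
$$N_y=\langle\,U,\ h^{-1}N_xh\mid x\text{ a basis element},\ hy\text{ occurs in }\partial x\,\rangle.$$
Each $N_y$ is a finitely generated subgroup of $N$. It is therefore finite-by-nilpotent, and has type $FP_\infty$.

A {\it cell} of degree $p\leq j$ is a coset $\zeta=gN_x$, labelled by a basis element $x$ of degree $p$. Its stabilizer is $G_\zeta=gN_xg^{-1}$. Its {\it facets} are the cells $ghN_y$ for which $hy$ occurs in $\partial x$. By the definition of $N_y$, the facets do not depend on the representative $g$, and $G_\zeta$ fixes each of them. Write $\zeta'\leq\zeta$, and call $\zeta'$ a {\it face} of $\zeta$, if $\zeta'$ is reached from $\zeta$ by passing to facets zero or more times. In that case $G_\zeta\leq G_{\zeta'}$. A set of cells is {\it closed} if it contains all faces of its members.

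The following construction is a variant of Wall's resolution for group extensions \cite{Wall}.

\begin{lemma}\label{P}
There is a complex $P=\bigoplus_\zeta P_\zeta$ of free $\BC G$-modules, finitely generated in each degree, such that:
\begin{enumerate}
\item $gP_\zeta=P_{g\zeta}$ and $\partial P_\zeta\subseteq\bigoplus_{\zeta'\leq\zeta}P_{\zeta'}$;
\item with the component of $\partial$ that preserves it, $P_\zeta$ is a free $\BC G_\zeta$-resolution of $\BC$, shifted by the degree of $\zeta$;
\item there are $\BC G$-chain maps $e:X_{\leq j}\to P$ and $f:P\to X$ such that $fe$ is chain homotopic to the inclusion of $X_{\leq j}$ in $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be the graded vector space with the cells as basis. The map $gx\mapsto gN_x$ makes $Z$ an augmented quotient complex of $X_{\leq j}$. For a closed set $\CS$, let $Z_\CS$ be its span, and put $P_\CS=\bigoplus_{\zeta\in\CS}P_\zeta$. We build $P$ by induction on the degree of the cells. At the same time we build a $\BC G$-chain map $\varepsilon:P\to Z$ which restricts to a surjective quasi-isomorphism $P_\CS\to Z_\CS$ for every closed $\CS$.

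Let $\zeta=N_x$ have degree $p$, and let $\CS$ be the set of its proper faces. Choose a free $\BC N_x$-resolution $E\to\BC$ which is finitely generated in each degree. The cycle $\partial\zeta\in Z_\CS$ is fixed by $N_x$. So the augmentation of $E$, followed by $1\mapsto\partial\zeta$, is a $\BC N_x$-chain map to $Z_\CS$ from $E$ shifted by $p-1$. (For $p=0$ it is the zero map.) It lifts to $P_\CS$, because $E$ is free and $P_\CS\to Z_\CS$ is a surjective quasi-isomorphism.

Let $P_\zeta$ be $E$ shifted by $p$, and make $P_\CS\oplus P_\zeta$ the mapping cone of the lift. On $P_\zeta$ let $\varepsilon$ be the augmentation followed by $1\mapsto\zeta$. Extend these definitions to the orbit of $\zeta$ by inducing from $N_x$ to $G$, and do this for each $x$ of degree $p$. The required property of $\varepsilon$ persists by the Five Lemma. This proves (1) and (2).

The quotient map $X_{\leq j}\to Z$ lifts through $\varepsilon$ to a chain map $e$. Since $P$ is free and $X$ is a resolution, the augmentation of $P$ lifts to a chain map $f$. Both $fe$ and the inclusion lift the identity of $\BC$, so they are homotopic.
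\end{proof}

As a $\BC G$-basis of $P$ we use the union of $\BC N_x$-bases of the summands $P_{N_x}$.

\subsection{Cochains with bounded support}

Let $\alpha=(\chi_1,\dots,\chi_k):G\to\BZ^k$, and let $\ell$ be the rank of its image. Thus $\ell=k-1\leq m-1$ in case (I), and $\ell=k\leq m$ in case (II). Let $V$ be the space of functions $Q\to\BC$ whose support has finite image under $\alpha$. The group $G$ acts on $V$ by translation.

If $Y$ is a free $\BC G$-module with a finite basis, evaluation at $1\in Q$ identifies $\Hom_G(Y,V)$ with the space of {\it bounded cochains} on $Y$. These are the $G'$-invariant linear maps $c:Y\to\BC$ such that, for each basis element $y$, we have $c(gy)=0$ unless $\alpha(g)$ lies in some finite set.

\begin{lemma}\label{nonzero}
$H^j(G;V)\neq0$ for some $j\leq\ell$.
\end{lemma}

\begin{proof}
Write $Q=Q_0\times Q_1$, where $Q_0$ is the kernel of the map induced by $\alpha$ and $Q_1\cong\BZ^\ell$. Then $V\cong\BC^{Q_0}\otimes\BC Q_1$. Suppose that $H^j(G;V)=0$ for all $j\leq\ell$.

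Dualize a resolution of $\BC$ by finitely generated free $\BC Q_0$-modules, and tensor it with $\BC Q_1$. This gives an exact sequence of $G$-modules
$$0\to\BC Q_1\to V^{n_0}\to V^{n_1}\to\cdots.$$
By dimension shifting, $H^j(G;\BC Q_1)=0$ for all $j\leq\ell$.

Now take the Koszul resolution of $\BC$ over $\BC Q_1$, with syzygies $\Omega_0=\BC$, $\Omega_1,\dots,\Omega_\ell\cong\BC Q_1$. By the previous paragraph, the connecting maps $H^i(G;\Omega_i)\to H^{i+1}(G;\Omega_{i+1})$ are injective for $i<\ell$. So $H^0(G;\BC)=\BC$ embeds in $H^\ell(G;\BC Q_1)=0$, which is absurd.
\end{proof}

A {\it twisted cochain} on $Y$ is an element of $\Hom_{G'}(Y,\BC_\psi)$. If $c$ is a bounded cochain, the formula $(\theta c)(gy)=\theta(g)c(gy)$, for basis elements $y$, defines a twisted cochain $\theta c$. Let $u:Y'\to Y$ be a fixed $\BC G$-map between free modules with finite bases. Then
\begin{equation}\label{commute}
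(\theta c)\circ u=\theta(c\circ u)\qquad\text{for all sufficiently large }L.
\end{equation}
To see this, evaluate both sides on $gy'$, with $y'$ a basis element. They differ only in having $\theta(gh)$ or $\theta(g)$ as the coefficient of a term $c(ghy)$, where $h$ lies in a finite set. If such a term is non-zero, then $\alpha(g)$ lies in a finite set independent of $L$. So $d(g)\geq\kappa(h)$ for large $L$, and (\ref{theta}) applies.

\subsection{Proof of Proposition \ref{main}}

Let $j\leq\ell$, and let $c$ be a bounded cochain on $X_j$ with $c\partial=0$. We will show that $c$ is the coboundary of a bounded cochain. This gives $H^j(G;V)=0$ for all $j\leq\ell$, contradicting Lemma \ref{nonzero}.

We make our choices in the following order. Let $\rho>0$ be an upper bound for $\kappa(h)$ and for all $|\chi_i(h)|$, where $h$ runs over the finitely many group elements that occur in the boundaries of basis elements of $X_{\leq j}$. Take $U$ from Lemma \ref{wall}. Then take $P$, $e$ and $f$ from Lemma \ref{P}. Finally take $L$ large enough for Lemma \ref{wall} and for the finitely many conditions imposed below. Since $N\leq G'$, the functions $\alpha$, $\chi$ and $d$ are well defined on cells.

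\medskip
{\it Step 1. There are a twisted cochain $\beta$ on $X_{j-1}$ and a number $s_0$ such that $\beta\partial=\theta c$, and $\beta(gx)=0$ for all basis elements $x$ whenever $\chi(g)\geq s_0$.}

In case (I) we have $j+1\leq m$, so $X_{j+1}$ has a finite basis. By (\ref{commute}), $(\theta c)\partial=0$. By Lemma \ref{wall}, $\psi$ is non-trivial on $N$, so $H^j(G';\BC_\psi)=0$ by Lemma \ref{vanish}. Hence $\beta$ exists. As $\chi=0$, we may take $s_0=1$.

In case (II) choose a $\BC G$-homotopy $\sigma$ with $1-\varphi=\partial\sigma+\sigma\partial$, independently of $L$. Applying (\ref{commute}) to $\partial\sigma:X_j\to X_j$ gives $(\theta c)\partial\sigma=0$. Therefore $(\theta c)(1-\varphi)=(\theta c)\sigma\partial$. Put
$$\beta=\sum_{n\geq0}(\theta c)\sigma\varphi^n.$$
The map $\varphi^n$ raises $\chi$ by at least $n$, and $\chi$ is bounded on the supports of $\theta c$ and $(\theta c)\sigma$. So the sum is finite on each chain, it vanishes on $gx$ when $\chi(g)$ is large, and $\beta\partial=\sum_n(\theta c)(\varphi^n-\varphi^{n+1})=\theta c$.

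\medskip
{\it Step 2. The wall and its inside.}

Let $\CW$ be the set of cells $\zeta$ such that $\psi$ is non-trivial on $G_\zeta$. Let $\CI$ be the set of cells $\zeta\notin\CW$ with $d(\zeta)>0$. Both sets are $G'$-invariant, and $\CW$ is closed. By Lemma \ref{wall}, every cell outside $\CW$ has $|d(\zeta)|>\rho$.

If $\zeta=gN_x\in\CI$, put $\theta(\zeta)=\theta(g)$. This does not depend on $g$, because $\theta(gn)=\psi(gng^{-1})\theta(g)=\theta(g)$ for $n\in N_x$. We claim:
\begin{equation}\label{inside}
\begin{gathered}
\text{if }\zeta'\leq\zeta\text{ and }\zeta'\notin\CW,\text{ then }\zeta\in\CI\text{ if and only if }\zeta'\in\CI,\\
\text{and in that case }\theta(\zeta)=\theta(\zeta').
\end{gathered}
\end{equation}
No cell between $\zeta'$ and $\zeta$ lies in $\CW$, so we may assume that $\zeta=gN_x$ and that $\zeta'=ghN_y$ is a facet. The numbers $d(\zeta)$ and $d(\zeta')$ differ by at most $\rho$, and both exceed $\rho$ in absolute value. So they have the same sign. If they are positive, then $d(g)>\rho\geq\kappa(h)$, and $\theta(gh)=\theta(g)$ by (\ref{theta}). This proves (\ref{inside}).

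Let $\gamma=(\theta c)f$, a twisted cochain on $P_j$. By (\ref{commute}), $\gamma=\theta(cf)$. Hence the cells $\zeta$ with $\gamma|P_\zeta\neq0$ have $\alpha(\zeta)$ in a finite set independent of $L$. Apply the last line of (\ref{theta}) to finite generating sets of the groups $N_x$. It shows that, for large $L$, all these cells lie in $\CI$.

\medskip
{\it Step 3. Clearing the wall.}

Put $\beta_0=\beta f$, so that $\beta_0\partial=\gamma$. Let $\CT$ be the set of faces of cells $\zeta$ with $\chi(\zeta)\geq s$. It is closed and $G'$-invariant. Since $P_{j-1}$ is finitely generated, Step 1 shows that $\beta_0$ vanishes on $P_\CT$ if $s$ is large enough. We fix such an $s$. (In case (I) we take $s=1$, and $\CT$ is empty.)

The cochain complex
\begin{equation}\label{rel}
\Hom_{G'}(P_{\CW\cup\CT}/P_\CT,\BC_\psi)
\end{equation}
is exact. Indeed, the degree of the cells gives it a finite filtration. By Lemma \ref{P}(2), the cohomology of each filtration quotient is a product of groups $H^*(G_\zeta;\BC_\psi)$ with $\zeta\in\CW$. These are zero by Lemma \ref{vanish}.

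As $\gamma$ vanishes on $P_\CW$, the restriction of $\beta_0$ to $P_{\CW\cup\CT}$ is a cocycle of (\ref{rel}). So it has the form $w\partial$, with $w$ in (\ref{rel}). Extend $w$ by zero to the other summands of $P_{j-2}$, and put $\beta_1=\beta_0-w\partial$. Then $\beta_1$ is a twisted cochain, $\beta_1\partial=\gamma$, and $\beta_1$ vanishes on $P_{\CW\cup\CT}$.

\medskip
{\it Step 4. Cutting off and untwisting.}

Define $\beta_2$ on $P_{j-1}$ by
$$\beta_2|P_\zeta=\begin{cases}\theta(\zeta)^{-1}\beta_1|P_\zeta&\text{if }\zeta\in\CI,\\0&\text{otherwise.}\end{cases}$$
This cochain is $G'$-invariant, because $\theta(a\zeta)=\psi(a)\theta(\zeta)$ for $a\in G'$. It can be non-zero only on cells in $\CI\setminus\CT$. These satisfy $\chi_i>-L$ for all $i$, and $\chi_1+\dots+\chi_k<s$. Only finitely many values of $\alpha$ meet these conditions, so $\beta_2$ is a bounded cochain.

We check that $\beta_2\partial=cf$. Let $\zeta\in\CI$. By (\ref{inside}), each face of $\zeta$ either lies in $\CW$, where $\beta_1$ vanishes, or lies in $\CI$ and has the same value of $\theta$ as $\zeta$. Hence on $P_\zeta$ we have
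$$\beta_2\partial=\theta(\zeta)^{-1}\beta_1\partial=\theta(\zeta)^{-1}\gamma=cf.$$
Now let $\zeta\notin\CI$. By (\ref{inside}), no face of $\zeta$ lies in $\CI$, so $\beta_2\partial$ vanishes on $P_\zeta$. By Step 2, $\gamma=\theta(cf)$ vanishes there too, and hence so does $cf$.

Finally, Lemma \ref{P}(3) gives a $\BC G$-homotopy $\tau$ with $fe-1=\partial\tau+\tau\partial$ on $X_{\leq j}$. Since $c\partial=0$, we obtain
$$c=cfe-c\tau\partial=(\beta_2e-c\tau)\partial.$$
Both $\beta_2e$ and $c\tau$ are bounded cochains on $X_{j-1}$. This completes the proof of Proposition \ref{main}, and with it that of Theorem A. \hfill$\square$

\section{Linear groups and their finiteness properties}\label{Linear}

We first prove Theorem B. A finitely generated linear group with no non-abelian free subgroup is virtually soluble \cite{Tits}. It is then virtually nilpotent-by-abelian, by the Lie--Kolchin--Mal'cev Theorem \cite[Ch.~3]{We}. So in either case $G$ has a subgroup $G_1$ of finite index with $G_1'$ nilpotent, and $G_1$ has type $FP_m(\BQ)$. Theorem A applies to $G_1$ with $N=G_1'$. By Theorem \ref{BS}, $\Sigma^1(G_1/G_1'')=\Sigma^1(G_1)$. Thus Theorem B holds for $G_1$.

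Restriction of characters from $G$ to $G_1$ is linear and injective. Moreover, a character of $G$ represents a point of $\Sigma^1(G)$, or of $\Sigma^m(G;\BQ)$, if and only if its restriction represents a point of the corresponding invariant of $G_1$ \cite[Sec.~9]{MMV}. Hence Theorem B holds for $G$.

\medskip

We turn to Theorem C. By Theorem B, $\Sigma^1(G)^c$ is $(n+1)$-tame. Regard it as a compact set of unit vectors in $\BR^n$. By Carath\'eodory's Theorem, its convex hull does not contain the origin. It therefore lies in an open hemisphere, and $G$ is constructible by Theorem \ref{BS}.

To see that the bound is sharp, let $p_0,\dots,p_n$ be distinct primes. Form the group $\BZ[1/(p_0\cdots p_n)]\rtimes\BZ^n$, in which the $i$th generator of $\BZ^n$ acts as multiplication by $p_i/p_0$. The complement of its invariant $\Sigma^1$ consists of the $n+1$ points given by the $p_i$-adic valuations. These are the vertices of a simplex with the origin in its interior. The group has type $FP_n$ by \cite{Ab}, but it is not constructible, by Theorem \ref{BS}. This proves Theorem C.

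\medskip
{\bf Example:} For triangular groups the obstruction can be read off from the matrices. Let $G$ be a finitely generated group of invertible upper triangular $r\times r$ matrices over a field $K$. For $1\leq i<r$, the group acts on $K$ by the affine maps $x\mapsto\lambda_i(g)x+\mu_i(g)$, where
$$\lambda_i(g)=g_{i,i}/g_{i+1,i+1},\qquad\mu_i(g)=g_{i,i+1}/g_{i+1,i+1}.$$
Call $i$ {\it active} if the resulting group of affine maps is not abelian.

Let $i$ be active, and let $v$ be a real valuation on $K$ such that $\chi=v\circ\lambda_i$ is non-zero. Then $[\chi]\in\Sigma^1(G)^c$. Indeed, $\mu_i(gs)=\lambda_i(g)\mu_i(s)+\mu_i(g)$, so $v\circ\mu_i$ is bounded below on the component of $1$ in the subgraph spanned by $G_\chi$. But it is not bounded below on $G'$, as one sees by conjugating a non-trivial translation.

By Theorem B, any relation $v_1\circ\lambda_{i_1}+\dots+v_m\circ\lambda_{i_m}=0$ among $m$ non-zero characters of this kind prevents $G$ from having type $FP_m(\BQ)$. For instance, suppose the entries lie in the ring of $S$-integers of a global function field, and that $\lambda_i$ has infinite image for some active $i$. Then the product formula shows that $G$ does not have type $FP_{|S|}(\BQ)$. For the full triangular group and integer coefficients, this is the upper bound in Bux's theorem \cite{Bux}.

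\begin{rem}
Tameness is not sufficient for finiteness in this class of groups. Abels's finitely presented triangular group \cite{Abels} has centre $\BZ[1/p]$, which lies in its second commutator subgroup. The quotient by the centre has the same $2$-tame set $\Sigma^1(G)^c$, but it does not have type $FP_2$. This shows that type $FP_m$ can be lost on passing to a quotient of a soluble linear group. Theorem A says that the largest metabelian quotient nevertheless satisfies the tameness condition of the $FP_m$-Conjecture. In particular, by \cite{Ab}, that quotient has type $FP_m$ whenever it has finite Pr\"ufer rank.
\end{rem}

\end{document}
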